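\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{mainprop}{Main Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\def\EE{\mathbb{E}}
\def\ZZ{\mathbb{Z}}
\def\ind{\mathbf{1}}
\def\eps{\varepsilon}
\def\dom{\triangleleft}
\def\sa{\mathsf{s}}
\def\ta{\mathsf{t}}

\begin{document}

\title{Contour deformation and the density of states of the Anderson model at weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Anderson model with a Gaussian potential of strength $\lambda$, Wegner's estimate bounds the density of states by $C/\lambda$. We prove that in dimension two, away from the centre and the edges of the band, the density of states stays bounded as $\lambda\to0$ and converges uniformly to that of the free operator. The same holds in dimension three at energies for which the Fermi surface is convex.

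We first move the contour of integration over the potential in a box into the complex domain. We then show, by a semi-classical analysis, that the deformed resolvent is close to a normal operator, whatever the environment outside the box.
\end{abstract}

\section{Introduction}

The density of states is the simplest spectral characteristic of a random operator, and the one for which perturbation theory in the disorder ought to be most reliable.

\vspace{1mm}\noindent
Take the standard example. Let $H_0$ be the adjacency operator of $\ZZ^d$, with symbol $e(k)=2\sum_j\cos k_j$, let $V_x$ be independent standard Gaussian variables, and set
\begin{equation}\label{eq:H}
H=H_0+\lambda V~.
\end{equation}
The density of states $\rho_\lambda$ is defined by
\[
\EE\,(H-z)^{-1}(0,0)=\int\frac{\rho_\lambda(E)\,dE}{E-z}~,\qquad \Im z>0~.
\]
As $\lambda\to0$, it converges weakly to $\rho_0$. For $d\geq2$, formal perturbation theory predicts pointwise convergence away from the critical values of $e$, and in particular a bound which does not depend on $\lambda$. The estimate of Wegner \cite{We} gives only
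\begin{equation}\label{eq:wegner}
\rho_\lambda(E)\leq C/\lambda~.
\end{equation}
It is a long-standing problem to remove the factor $1/\lambda$. As far as we know, (\ref{eq:wegner}) has remained the best pointwise bound inside the band in every dimension $d\geq 2$.

Much more is known in other regimes. The density of states is analytic at strong disorder (Edwards and Thouless \cite{ET}; Constantinescu, Fr\"ohlich and Spencer \cite{CFS}). For Gaussian band matrices, pointwise convergence was proved by Disertori, Pinson and Spencer \cite{DPS} in dimension three and by Disertori and Lager \cite{DL} in dimension two. In dimension one there are weak disorder expansions (Campanino and Klein \cite{CK}). There, pointwise convergence fails at the centre of the band, although $\rho_0$ is smooth at that point (Kappus and Wegner \cite{KW}).

\vspace{2mm}\noindent
For (\ref{eq:H}) in $d\geq2$, Schenker \cite{Sch} and Hislop, Klopp and Schenker \cite{HKS} proved that the integrated density of states is H\"older continuous uniformly in $\lambda$, with an exponent smaller than one. Other works describe the resolvent at a distance $\eta$ from the real axis, or the dynamics up to time $1/\eta$, for $\eta$ of order $\lambda^2$ or smaller by a small power of $\lambda$. We refer to Poirot \cite{Po} and Magnen, Poirot and Rivasseau \cite{MPR} for $d=2$, to Erd\H{o}s, Salmhofer and Yau \cite{ESY} for $d=3$, and to Black, Drogin and Hern\'andez \cite{BDH} for all $d\geq2$. The last of these is the closest to the present paper in method. The obstacle to going further is that $\rho_\lambda$ involves the limit $\eta\to0$ at fixed $\lambda$, in which the resolvent is not close to any deterministic operator.

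We solve the problem in dimension two, and in dimension three for convex Fermi surfaces. Theorem~\ref{thm} states in particular that, for some $c>0$,
\begin{equation}\label{eq:goal}
\|\rho_\lambda-\rho_0\|_{L_\infty(I)}\leq C_I\lambda^{c}
\end{equation}
for small $\lambda$ and every compact interval $I$ in $\{0<|E|<4\}$ if $d=2$, or in $\{2<|E|<6\}$ if $d=3$. We do not treat non-Gaussian potentials, non-convex Fermi surfaces, or derivatives of $\rho_\lambda$.

\vspace{2mm}\noindent
The use of a contour deformation is suggested by the work of Disertori and Sodin \cite{DS} on transfer operators with complex action: they deform the contour until the relevant operator is close to a normal one, and only then apply semi-classical analysis. To see what a deformation can do here, look at a single site. The shift $V\gets V-i$, which goes back to \cite{ET,CFS}, gives
\[
\EE\,\frac1{\lambda V-z}=\EE\,\frac{e^{iV+1/2}}{\lambda V-z-i\lambda}~.
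\]
Thus the spectral parameter is moved away from the real axis, at the price of a bounded complex weight. For the same price one can introduce an absorption $\lambda|\Lambda|^{-1/2}$ throughout a box $\Lambda$. We take $\Lambda$ slightly larger than the mean free path $\lambda^{-2}$, so the absorption is slightly smaller than $\lambda^{d+1}$. It remains to prove that the deformed resolvent is close to a Fourier multiplier, knowing nothing about the operator outside $\Lambda$.

We do this first for any absorption above $\lambda^{4-o(1)}$, by expanding the resolvent in wave packets. This is more than enough for $d=2$. For $d=3$ it just fails to suffice, and a second argument is needed to cross the threshold.

Several ingredients come from elsewhere. Self-consistent equations were applied to (\ref{eq:H}) in \cite{BDH}. The induction on the spectral parameter and the moment bounds by integration by parts are standard for random matrices \cite{EYY,HKR}. The strength of momentum conservation on a curved Fermi surface was exploited in \cite{FMRT,Po,MPR}.

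The main technical result is stated in Section~\ref{s:result}, where we also perform the deformation. Section~\ref{s:prelim} contains deterministic estimates, which are used in the proof in Section~\ref{s:proof}. In Section~\ref{s:applic} we deduce (\ref{eq:goal}), a Wegner estimate with the asymptotically exact constant, and a Cauchy law for the Green function.

\section{Main result}\label{s:result}

\subsection{Statement of the main technical result}

Let $d\in\{2,3\}$, and fix a compact interval $I\subset\{2d-4<|E|<2d\}$. For $E\in I$, the Fermi surface $S_E=\{e=E\}$ is a smooth convex surface with non-vanishing Gaussian curvature. Denote
\[
R(z)=(H_0-z)^{-1}~,\qquad m_0=R(E+i0)(0,0)~,\qquad\text{so that}\quad \Im m_0=\pi\rho_0(E)>0~.
\]
For a small constant $\kappa>0$, set
\[
L=\lceil\lambda^{-2-\kappa}\rceil~,\qquad \Lambda_a=\ZZ^d\cap[-aL,aL]^d~,\qquad\Lambda=\Lambda_1~.
\]
A {\em boundary condition} is a deterministic complex matrix $\Sigma$ on $\Lambda$ such that
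\begin{enumerate}[B1)]
\item $\Sigma^T=\Sigma$ and $\Im\Sigma\geq0$;
\item $\Sigma(x,y)=0$ unless both $x$ and $y$ have a neighbour outside $\Lambda$.
\end{enumerate}
No bound on its norm is assumed. Let $H_\Lambda$ be the restriction of $H$ to $\Lambda$, and
\begin{equation}\label{eq:G}
G(\zeta)=(H_\Lambda-\Sigma-E-\zeta)^{-1}~,\qquad\Im\zeta>0~.
\end{equation}
This matrix is symmetric, and
\begin{equation}\label{eq:ward}
\Im G\geq(\Im\zeta)\,G^*G~,\qquad \Im G\geq(\Im\zeta)\,GG^*~,\qquad\|G\|\leq1/\Im\zeta~.
\end{equation}

\begin{mainprop}
Let $\kappa>0$ be sufficiently small, and let $\lambda<\lambda_0(I,\kappa)$. Then, for every $E\in I$, every boundary condition, and $\lambda^{d+1+2\kappa}\leq\eta\leq2\lambda^2$,
\[
\frac1{|\Lambda_{0.1}|}\sum_{x\in\Lambda_{0.1}}\EE\,|G_{xx}(i\eta)-m_0|^2\leq\lambda^{4\kappa}~.
\]
\end{mainprop}

\subsection{The main corollary}

For averages of analytic observables, the lower bound on $\eta$ can be removed.

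\begin{cor}\label{cor}
Let $\Phi$ be the identity, or an analytic function on the upper half-plane with $|\Phi|\leq1$. In the setting of the Main Proposition, for all $0<\eta\leq\lambda^2$,
\[
\Big|\frac1{|\Lambda_{0.1}|}\sum_{x\in\Lambda_{0.1}}\EE\,\Phi(G_{xx}(i\eta))-\Phi(m_0)\Big|\leq C\lambda^{2\kappa}~.
\]
\end{cor}

\begin{proof}
Let $\xi=|\Lambda|^{-1/2}\sum_{x\in\Lambda}V_x$ and $\eta_\Lambda=\lambda|\Lambda|^{-1/2}$. On $\Lambda$ we have $\lambda V=\lambda V^\perp+\eta_\Lambda\xi$, where $\xi$ is standard Gaussian and independent of $V^\perp$. For fixed $V^\perp$, the matrix $G(i\eta)$ depends only on $i\eta-\eta_\Lambda\xi$. Hence $\Phi(G_{xx}(i\eta))$ is analytic and bounded in $\Im\xi\leq0$. Shifting the contour, $\xi\gets\xi-i$, we obtain
\[
\EE\,\big[\Phi(G_{xx}(i\eta))-\Phi(m_0)\big]=\EE\,e^{i\xi+1/2}\big[\Phi(G_{xx}(i\eta+i\eta_\Lambda))-\Phi(m_0)\big]~.
\]
The weight has modulus $\sqrt e$, and $|\Phi(w)-\Phi(m_0)|\leq C|w-m_0|$ by the Schwarz lemma. Since $\eta_\Lambda\asymp\lambda^{d+1+d\kappa/2}$, the Main Proposition applies to $\eta+\eta_\Lambda$.
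\end{proof}

\section{Preliminaries: free resolvent and wave packets}\label{s:prelim}

We choose first $\kappa$, then $\eps\ll\kappa$, and then $\lambda_0$. We write $a\lesssim b$ if $a\leq C\lambda^{-C'\eps}b$, where $C'$ is an absolute constant and $C$ may depend on $I,\kappa,\eps$. A quantity is {\em negligible} if it is $O(\lambda^p)$ for every $p$, and an event is {\em overwhelming} if its complement has negligible probability. Our estimates are applied to functions bounded by a fixed power of $1/\lambda$, and negligible terms are omitted from the formul{\ae}.

The measure $dk$ on the torus has total mass one. We use both the inner product $\langle\cdot,\cdot\rangle$ and the bilinear pairing $(u,v)=\sum u(z)v(z)$. For operators, $\|\cdot\|_p$ is the Schatten norm.

\subsection{The normal approximation}

\begin{lemma}\label{l:contour}
There are $c,C>0$ such that, if $\Im\omega>0$, $|\Re\omega-E|\leq c$ and $|q_1|,\dots,|q_n|\leq c$, then
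\[
\Big|\int\prod_{j=1}^n\frac1{e(k+q_j)-\omega}\,dk\Big|\leq C^n~.
\]
\end{lemma}

\begin{proof}
Deform the torus by $k\gets k-i\tau\nabla e(k)$, $0\leq\tau\leq\tau_0$. The real part of $e(k+q-i\tau\nabla e(k))$ is $e(k)+O(|q|+\tau^2)$, and its imaginary part is $-\tau(|\nabla e(k)|^2+O(|q|+\tau^2))$. Near $S_E$, the gradient does not vanish. Thus, for small $\tau_0$ and $c$, no denominator vanishes during the deformation, and at $\tau=\tau_0$ all of them are bounded away from zero.
\end{proof}

For $\Im\zeta>0$, the equation $m=R(E+\zeta+\lambda^2m)(0,0)$ has a unique solution with $\Im m>0$, and it is analytic in $\zeta$ (Pastur \cite{Pa}). We shall compare $G(\zeta)$ with the normal operator
\[
M=R(\omega)~,\qquad\omega=E+\zeta+\lambda^2m(\zeta)~.
\]
Taking imaginary parts in the equation, we get
\begin{equation}\label{eq:sumrule}
\lambda^2\sum_x|M(0,x)|^2=\lambda^2\Im m/\Im\omega\leq1~,
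\end{equation}
whence $|m|\leq1/\lambda$. In the rest of this section $\zeta=i\eta$, with any $\eta>0$. Lemma~\ref{l:contour} with $n=1,2$ then gives
\begin{equation}\label{eq:m}
|m|\leq C~,\qquad m=m_0+O(\lambda^2+\eta)~,\qquad\Im\omega\geq c\lambda^2~.
\end{equation}

The next lemma expresses the curvature of $S_E$. Let
\[
h(k)=(|e(k)-E|+\lambda)^{-1}~.
\]

\begin{lemma}\label{l:geom}
For $\lambda^2\leq t'\leq t$ and $q\neq0$,
\begin{equation}\label{eq:two}
\big|\{k:\ |e(k)-E|\leq t',\ |e(k-q)-E|\leq t\}\big|\lesssim t'\,(t/|q|)^{(d-1)/2}~.
\end{equation}
Moreover, for $\varrho\geq\lambda$ and any $k'$,
\begin{equation}\label{eq:three}
\int_{|k-k'|\leq\varrho}h(k)\,dk\lesssim\varrho^{d-1}~,\qquad\|h*h*h\|_\infty\lesssim1~.
\end{equation}
\end{lemma}

\begin{proof}
Consider a compact family of smooth functions $\Psi$ on a compact manifold, such that every critical point at which $\Psi=0$ is non-degenerate. By the Morse lemma with parameters, the measure of $\{|\Psi|\leq t\}$ is at most $C\sqrt t$ in dimension one, and at most $Ct\log(2+1/t)$ in higher dimension. The same holds for small perturbations of the family. Recall also that the normals at $p,p'\in S_E$ are parallel only if $p'=\pm p$, and that the Hessian $Q$ of $e$ at $p$ is definite on the tangent space.

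For (\ref{eq:two}), we may assume that $t'$ is small. Apply the coarea formula, and take $\Psi(p)=(e(p-q)-e(p))/|q|$ on $S_{E'}$, $|E'-E|\leq t'$. This family is compactified by its limits $-\hat q\cdot\nabla e$, $|\hat q|=1$, which have no critical zeros since $Q(\hat q)\neq0$ for tangent $\hat q$. For $q\neq0$, a critical zero requires $q=2p$, and then the Hessian is $2Q/|q|$.

The first bound in (\ref{eq:three}) follows from the coarea formula. For the second, decompose $h$ dyadically. It suffices to show that, for $\lambda\leq t_1,t_2\leq t_3$, the convolution of the three indicators of $\{|e-E|\leq t_j\}$ is $\lesssim t_1t_2t_3$. We may assume that $t_3$ is small. Take $\Psi(p_1,p_2)=e(k-p_1-p_2)-E$ on $S_E\times S_E$. At a critical zero, the points $p_1$, $p_2$, $k-p_1-p_2$ are equal to $\sigma_1p$, $\sigma_2p$, $p$, with signs $\sigma_j$. In tangent coordinates the Hessian is
\[
Q(x_1+x_2)+\sigma_1Q(x_1)+\sigma_2Q(x_2)~.
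\]
It is non-degenerate, because $(1+\sigma_1)(1+\sigma_2)-1\neq0$. The resulting bound persists on nearby products $S_{E_1}\times S_{E_2}$, and we integrate it over $E_1,E_2$.
\end{proof}

We shall use the Combes--Thomas bound: if $U$ is a bounded multiplication operator with $\Im U\geq t$, $0<t\leq1$, then
\begin{equation}\label{eq:CT}
|(H_0-U)^{-1}(x,y)|\leq2t^{-1}e^{-ct|x-y|}~.
\end{equation}
(Conjugation by $e^{\alpha\cdot x}$, $|\alpha|\leq ct$, changes $H_0$ by at most $t/2$ in norm.)

\begin{lemma}\label{l:M}
$M(x,y)$ is negligible for $|x-y|\geq\lambda^{-2-\eps}$, and
\begin{equation}\label{eq:Mpoint}
|M(x,y)|\lesssim(1+|x-y|)^{-(d-1)/2}~.
\end{equation}
The kernel $K(x)=\lambda^2M(0,x)^2$ satisfies $\|K\|_1\leq1$ and $\|K^{*100}\|_1\leq\lambda^{40}$.
\end{lemma}

\begin{proof}
The first claim follows from (\ref{eq:CT}). The Fourier transform of a smooth measure on a surface of non-vanishing curvature decays as $|x|^{-(d-1)/2}$ \cite[Chapter VIII]{St}. Integrating over the level sets near $S_E$, we get (\ref{eq:Mpoint}); away from $S_E$ the symbol is smooth. The bound on $\|K\|_1$ is (\ref{eq:sumrule}). Next,
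\[
\widehat K(q)=\lambda^2\int\frac{dk}{(e(k)-\omega)(e(k-q)-\omega)}
\]
is $O(\lambda^2)$ for $|q|\leq c$ by Lemma~\ref{l:contour}, and is $\lesssim\lambda$ for $|q|\geq c$ by (\ref{eq:two}). Thus $\|K^{*100}\|_2\lesssim\lambda^{100}$, while $K^{*100}$ is negligible outside a ball of radius $100\lambda^{-2-\eps}$.
\end{proof}

\subsection{Wave packets}

Let $W=\lceil1/\lambda\rceil$, and call a cube of side $W$ a {\em cell}. This is the smallest scale on which a wave packet does not spread during the mean free time $W^2$. Let $g(z)=\mathrm{const}\cdot g_0(z/W)$, $\|g\|=1$, where $g_0\geq0$ is smooth, supported in $[-1,1]^d$, and equal to one on $[-\frac12,\frac12]^d$. Set $w_{x,k}(z)=g(z-x)e^{ik\cdot z}$. Then
\begin{equation}\label{eq:frame}
\psi=\sum_{x\in\ZZ^d}\int(w_{x,k},\psi)\,\bar w_{x,k}\,dk~,\qquad\int|(w_{x,k},\psi)|^2dk=\sum_zg(z-x)^2|\psi(z)|^2~.
\end{equation}

We write $\psi\dom a$ in a region if $|(w_{x,k},\psi)|\lesssim W^{-d/2}a(k)$ for all $k$ and all $x$ in that region. Let $\Theta(k)=W^d(1+W|k|)^{-10}$, so that $\|\Theta\|_1\leq C$. Summation by parts gives
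\begin{equation}\label{eq:www}
\Big|\sum_zw_{x,k}\,\bar w_{x_1,k_1}\bar w_{x_2,k_2}\Big|\leq CW^{-3d/2}\,\Theta(k-k_1-k_2)~,
\end{equation}
and the sum vanishes unless $|x_j-x|\leq CW$. Therefore, up to a boundary layer of width $CW$,
\begin{equation}\label{eq:product}
\psi_1\dom a_1~,\quad\psi_2\dom a_2\quad\Longrightarrow\quad\psi_1\psi_2\dom\Theta*a_1*a_2~.
\end{equation}

A {\em packet}, with centre $x$ and momentum $k$, is a vector
\[
u_{x,k}=w_{x,k}/n(k)~,\qquad n(k)=W^{-1/2}h(k)~.
\]
Note that $n^2\leq h$, $\|u_{x,k}\|\leq CW^{1/2}$ and $\bar u_{x,k}=u_{x,-k}$. A {\em test vector} is a packet or, only if $d=3$, a point mass $\delta_y$ (with centre $y$). For packets $u,v$ with momenta $k,k'$, let
\[
\theta=\theta(u,v)=\lambda+\min(|k-k'|,|k+k'|)~,
\]
and let $\theta(u,\delta_y)=1$. By (\ref{eq:three}),
\begin{equation}\label{eq:theta}
\int n(k)^2\,\theta(u_{x,k},v)^{-1}\,dk\lesssim1~.
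\end{equation}

\begin{lemma}\label{l:tubes}
For every packet $u$ there is a tube $T_u$, consisting of $\lesssim W$ cells within distance $\lesssim W^2$ of the centre of $u$, such that
\begin{equation}\label{eq:tube}
|Mu|\lesssim W^{-(d-1)/2}\,\ind_{T_u}~.
\end{equation}
For two packets, $T_u\cap T_v$ is covered by $\lesssim1/\theta$ cells. If $d=3$,
\begin{equation}\label{eq:tubepoint}
\sum_{\text{cells }\square\subset T_u}\|M\delta_y\|_{\ell_2(\square)}\lesssim W^{1/2}~.
\end{equation}
For every test vector $v$,
\begin{equation}\label{eq:born}
\lambda\|Mv\|\lesssim1~,\qquad\lambda\|Mu\cdot Mv\|\lesssim\lambda^{d/2}\theta^{-1/2}~.
\end{equation}
Finally, if $\psi\dom a$ within distance $CW$ of $T_u$, and $v$ is a packet, then
\begin{align}
\lambda^2|(Mu,\psi)|&\lesssim W^{-(d+1)/2}\,\|a\|_\infty~,\label{eq:pair1}\\
\lambda^2|(Mu\cdot Mv,\psi)|&\lesssim W^{-d-1}\theta^{-1}\|a\|_\infty~.\label{eq:pair2}
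\end{align}
\end{lemma}

\begin{proof}
The Fourier transform of $w=w_{x,k}$ is a rapidly decaying bump of width $1/W$ about $k$, with $L_1$ norm at most $CW^{-d/2}$. If $|e(k)-E|\geq\lambda^{1-\eps}$, the symbol of $M$ is of size at most $Ch(k)$ near $k$, and is smooth on the scale $1/W$. Then $|Mw|\leq Ch(k)W^{-d/2}$, and $Mw$ is negligible outside the ball of radius $\lambda^{-\eps}W$ about $x$. The cells meeting this ball form $T_u$.

Otherwise $W\lesssim h(k)$ and $|\nabla e(k)|\geq c$. Write $M=i\int_0^\infty e^{-i\tau(H_0-\omega)}d\tau$. By (\ref{eq:m}), only $\tau\leq\lambda^{-2-\eps}$ contributes. For these $\tau$, we have $|e^{-i\tau H_0}w|\leq CW^{-d/2}$. By non-stationary phase, this function is negligible farther than $\lambda^{-2\eps}W$ from $x+\tau\nabla e(k)$. Integration over $\tau$ gives (\ref{eq:tube}), with a tube of direction $\nabla e(k)$.

By curvature, the angle between the axes of two such tubes is at least $c\theta-C\lambda^{1-\eps}$. This gives the bound on the intersection. By (\ref{eq:Mpoint}), a cell at distance $jW$ from $y$ contributes $\lesssim W^{1/2}/(1+j)$ to (\ref{eq:tubepoint}). These facts and (\ref{eq:sumrule}) imply (\ref{eq:born}).

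The coefficients $\langle w_{x',k'},Mu\rangle$ are $\lesssim W^{1/2}$, and are negligible unless $x'$ is near $T_u$ and $|k'-k|\lesssim1/W$. Hence $\sum_{x'}\int|\langle w_{x',k'},Mu\rangle|\,dk'\lesssim W^{3/2}$. For $Mu\cdot Mv$, whose Fourier transform is concentrated near the sum of the two momenta, the corresponding bound is $W^{1-d/2}/\theta$. Now (\ref{eq:pair1}) and (\ref{eq:pair2}) follow from (\ref{eq:frame}).
\end{proof}

\section{Proof of the Main Proposition}\label{s:proof}

Let $X=G-M$ on $\Lambda$. We measure it by the array
\[
Y_{uv}=(u,Xv)~,\qquad u\text{ a packet},\quad v\text{ a test vector}~.
\]
Two sizes have to be tracked: that of a single entry, and the slightly smaller local mean square of $Xv$. Set
\[
A=\lambda^{d-2+3\kappa}~,\qquad\mu=\lambda^\kappa A~,\qquad A_{uv}=A+\lambda^{d/2-2\kappa}\theta^{-1/2}~.
\]
For a box $D$ and an array $y$, define
\begin{equation}\label{eq:norm}
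\|y\|_D=\max\bigg\{\max_{u,v}\frac{|y_{uv}|}{A_{uv}}~,\ \max_{x,v}\frac1\mu\Big(\int n(k)^2|y_{u_{x,k}v}|^2dk\Big)^{1/2}\bigg\}~,
\end{equation}
where $x$ and the centres of $u,v$ lie in $D$.

Let us record what the bound $\|Y\|_D\leq2$ implies. By (\ref{eq:frame}), for every cell $\square$ and every $v$ centred in $D$,
\begin{equation}\label{eq:mass}
\|Xv\|^2_{\ell_2(\square\cap D)}\leq CW^d\mu^2~.
\end{equation}
The function $f(z)=X_{zz}$ is expressed in terms of $Y$ by
\begin{equation}\label{eq:synth}
f=\sum_{x_1,x_2}\iint n(k_1)n(k_2)\,Y_{u_{x_1,k_1}u_{x_2,k_2}}\,\bar w_{x_1,k_1}\bar w_{x_2,k_2}\,dk_1dk_2~.
\end{equation}
Write $A_{uv}=A\,\varpi(k,k')$ for packets with momenta $k,k'$. Let $h_v=h\,\varpi(\cdot,k')$ for a packet $v$, and $h_v=h$ for a point mass. From (\ref{eq:www}) we get, in $D$ less a layer of width $CW$,
\begin{equation}\label{eq:dom}
Xv\dom AW^{(d-1)/2}h_v~,\qquad f\dom AW^{d-1}\,\Theta*b~,
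\end{equation}
where $b(q)=\int h(k)h(q-k)\varpi(k,q-k)\,dk$. We claim that
\begin{equation}\label{eq:conv}
\|h_v*h_{v'}*h_{v''}\|_\infty+\|b*h_v\|_\infty+\|b\|_2\lesssim1~,\qquad\|b\|_\infty\lesssim W\max\varpi~.
\end{equation}
For $d=2$ we have $\varpi\leq2$, and this follows from (\ref{eq:three}) and $\|h*h\|_2^2=h^{*4}(0)$. For $d=3$ we have $\varpi\leq2+\lambda^{-5\kappa}\ind_{\theta\leq\lambda^{0.9}}$. Thus $h_v$ is at most $2h$ plus a function of $L_1$ norm $\lesssim\lambda^{1.8-5\kappa}$, and
\[
\|h_v\|_\infty\lesssim\lambda^{-1-5\kappa}~,\qquad b(q)\lesssim(h*h)(q)+1+\lambda^{-1-5\kappa}\ind_{|q|\leq\lambda^{0.9}}~.
\]
Young's inequality now reduces (\ref{eq:conv}) to (\ref{eq:three}). In particular, by (\ref{eq:frame}), in the same region
\begin{equation}\label{eq:frms}
W^{-d}\|f\|^2_{\ell_2(\square)}\lesssim A^2W^{d-2}~,\qquad\text{and}\quad|f|\lesssim WA\quad\text{if }d=3~.
\end{equation}
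The last bound uses (\ref{eq:dom}) for point masses.

\vspace{2mm}\noindent
The proof rests on three lemmata. The first holds in both dimensions. Let
\[
\eta_*=\lambda^{4-11\kappa}~.
\]

\begin{lemma}\label{l:local}
The event $\Omega$ that $\|Y(i\eta)\|_{\Lambda_{0.5}}\leq1$ for all $\eta\geq\eta_*$ is overwhelming, uniformly in $E$ and $\Sigma$.
\end{lemma}

The other two concern $d=3$ and $\lambda^{4+2\kappa}\leq\eta\leq\eta_*$. In this range we can afford to lose powers of $\lambda^{-\kappa}$, and we write $a\lessapprox b$ if $a\leq C\lambda^{-C'\kappa}b$ with an absolute constant $C'$. Denote
\[
p_\eta(z)=G_{zz}(i\eta)-m_0~,\qquad\Delta(\eta,a)=L^{-3}\,\EE\|p_\eta\|^2_{\ell_2(\Lambda_a)}~.
\]
Let $\gamma=1/10$ and $r=\lambda^{-2+2\gamma}$. Let $j(z)=r^{-3}j_0(z/r)$, where $j_0$ is an even Schwartz probability density whose Fourier transform is supported in the unit ball. Then $\sum j=1$, and $\widehat j$ is supported in $|q|\leq1/r$. Let $0\leq\chi\leq1$ be smooth on the scale $L$, equal to one on $\Lambda_{0.3}$ and supported in $\Lambda_{0.35}$.

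\begin{lemma}\label{l:high}
On $\Omega$, we have $|G_{zz}(i\eta)|\lessapprox1$ for $z\in\Lambda_{0.45}$ and all $\eta\geq\lambda^{4+2\kappa}$. If also $\eta\leq\eta_*$, then
\[
\|\chi p_\eta-j*(\chi p_\eta)\|^2\lessapprox\lambda^{\gamma/32}L^3~.
\]
\end{lemma}

\begin{lemma}\label{l:step}
For $\lambda^{4+2\kappa}\leq\eta\leq\eta_*$ and $0.1\leq a\leq0.3$,
\[
\Delta(\eta,a-\tfrac1{200})\lessapprox\lambda^{\gamma/32}+\Delta(\lambda^{-\kappa/2}\eta,a)~.
\]
\end{lemma}

\begin{proof}[Proof of Main Proposition]
Let $\eta_*\leq\eta\leq2\lambda^2$. By Lemma~\ref{l:local}, (\ref{eq:frms}) and (\ref{eq:m}), the mean of $\EE|G_{xx}-m_0|^2$ over $\Lambda_{0.3}$ is $\lesssim\lambda^{d-2+6\kappa}$; outside $\Omega$ we use $\|G\|\leq1/\eta$. For $d=2$ this covers the whole range of $\eta$.

For $d=3$ and $\eta<\eta_*$, we have $\eta_*/\eta\leq\lambda^{-13\kappa}$. At most $26$ applications of Lemma~\ref{l:step} therefore give $\Delta(\eta,0.1)\lessapprox\lambda^{\gamma/32}$. This suffices when $\kappa$ is small.
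\end{proof}

\subsection{Absorption above $\eta_*$}

Lemma~\ref{l:local} is deduced from the following self-improving estimate. For a box $D$, let $D^-$ be $D$ with a boundary layer of width $\lambda^{-2-\kappa/2}$ removed. This layer is much wider than the range of $M$.

\begin{lemma}\label{l:improve}
For every box $D\subset\Lambda_{0.9}$, the following event is overwhelming: for all $\eta\in[\eta_*,\lambda^{-10}]$,
\[
\|Y(i\eta)\|_D\leq\tfrac12\quad\Longrightarrow\quad\|Y(i\eta)\|_{D^{--}}\leq\lambda^{\kappa/7}~.
\]
\end{lemma}

Each application shrinks the box, so we cannot lower $\eta$ in very small steps. Analyticity allows steps of a fixed ratio.

\begin{proof}[Proof of Lemma~\ref{l:local}]
Since $\|X\|\leq2/\Im\zeta$, we have $\|Y(\zeta)\|_{\Lambda_{0.9}}\leq\lambda^{-3}/\Im\zeta$. For a small constant $c>0$, let
\[
\eta_l=\max((1-c)^l\lambda^{-10},\eta_*)~,\qquad D_0=\Lambda_{0.9}~,\qquad D_{l+1}=D_l^{--}~.
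\]
We reach $\eta_*$ after $O(\log1/\lambda)$ steps, and all these boxes contain $\Lambda_{0.5}$. Assume the events of Lemma~\ref{l:improve} for all of them. We show by induction that
\[
\|Y(i\eta)\|_{D_l}\leq\lambda^{\kappa/7}\quad\text{for all }\eta\geq\eta_l~.
\]
This is clear for $l=0$. Suppose it holds for $l$. The function $\log\|Y(\zeta)\|_{D_l}$ is subharmonic, and is at most $10\log(1/\lambda)$ in the disc $|\zeta-i\eta_l|\leq\eta_l/2$. On the upward radius of this disc it is at most $\frac\kappa7\log\lambda$. Slit the disc along that radius. Seen from a point $i\eta$ with $\eta\in[\eta_{l+1},\eta_l]$, the circle has harmonic measure at most $C\sqrt c$, as one checks by taking a square root. If $c=c(\kappa)$ is small, it follows that $\|Y(i\eta)\|_{D_l}\leq\frac12$. Lemma~\ref{l:improve} completes the step.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:improve}]
Fix $\eta$. Denote $\partial_z=\partial/\partial V_z$. For a vector field $a=(a_z)_{z\in D}$, let $\partial^*a=\sum_z(V_za_z-\partial_za_z)$. Gaussian integration by parts reads $\EE[F\,\partial^*a]=\EE[a\cdot\nabla F]$. Also,
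\begin{equation}\label{eq:dY}
\partial_zY_{uv}=-\lambda\,(Gu)(z)\,(Gv)(z)~.
\end{equation}
Introduce the deterministic array
\[
\ta_{uv}=\mu+A\lambda/\theta+\lambda^{d/2-2\kappa}\theta^{-1/2}~.
\]
By (\ref{eq:theta}) and $\theta\geq\lambda$, we have $\|\ta\|_D\lesssim1$. In the first two steps, all bounds are stated on the event $\|Y\|_D\leq2$.

\vspace{2mm}\noindent
{\bf Step 1: the equation.} Let $u,v$ be centred in $D^-$. Extend $Gv$ by zero, and write $(u,Gv)=(Mu,(H_0-\omega)Gv)$. The function $Mu$ is negligible outside $D$. In $D$, by B2), $(H_0-\omega)Gv=v-(\lambda V+\lambda^2m)Gv$. Hence
\begin{equation}\label{eq:resolvent}
Y_{uv}=-\sum_{z\in D}(Mu)(z)\,(\lambda V_z+\lambda^2m)\,(Gv)(z)~.
\end{equation}
Let $a_{uv}=-\lambda\,\ind_D\,Mu\cdot Gv$. Since $\partial_z(Gv)(z)=-\lambda G_{zz}(Gv)(z)$ and $G_{zz}=m+f(z)$, the matrix $Z=X-\lambda^2M(\ind_Df)M$ satisfies
\begin{equation}\label{eq:Z}
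Z_{uv}:=(u,Zv)=\partial^*a_{uv}+r_{uv}~,\qquad r_{uv}=\lambda^2(Mu,\ind_D\,f\cdot Xv)~.
\end{equation}
By (\ref{eq:dom}), (\ref{eq:conv}), (\ref{eq:product}) and (\ref{eq:pair1}),
\begin{equation}\label{eq:r}
|r_{uv}|\lesssim W^{-(d+1)/2}A^2W^{3(d-1)/2}=W^{d-2}A^2\lesssim\lambda^{2\kappa}\mu~.
\end{equation}

Next we recover $Y$ from $Z$. The diagonal of $Z$ is $f-K*(\ind_Df)$. By Lemma~\ref{l:M}, on the tubes of packets centred in $D^{--}$,
\[
f=J*\diag Z+O(\lambda^{30})~,\qquad J=\sum_{l=0}^{99}K^{*l}~,\qquad\|J\|_1\leq100~.
\]
For an array $y$ on $D^-$, let $f^y$ be given by (\ref{eq:synth}) with $y$ in place of $Y$ and $x_1,x_2\in D^-$. For $u,v$ centred in $D^{--}$, put
\[
(\mathcal Ly)_{uv}=\lambda^2(Mu\cdot Mv,\,J*f^y)~.
\]
The map $\mathcal L$ is linear and deterministic, and $Y=(1+\mathcal L)Z+O(\lambda^{20})$ on $D^{--}$. Moreover,
\begin{equation}\label{eq:L}
|(\mathcal Ly)_{uv}|\lesssim\ta_{uv}\,\|y\|_{D^-}~.
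\end{equation}
Indeed, let $\|y\|_{D^-}\leq1$. The bound on $f$ in (\ref{eq:dom}) and the first bound in (\ref{eq:frms}) hold for $f^y$, and by translation for $J*f^y$. If $v$ is a packet, (\ref{eq:pair2}) and (\ref{eq:conv}) bound the left-hand side of (\ref{eq:L}) by $A(\max\varpi)\lambda/\theta\leq\ta_{uv}$. If $v$ is a point mass, we apply the Cauchy--Schwarz inequality in each cell. Then (\ref{eq:tube}) and (\ref{eq:tubepoint}) give the bound $\lambda^2W^{-1}W^{1/2}\cdot AW^2\leq\mu$.

\vspace{2mm}\noindent
{\bf Step 2: the fluctuations.} Let $u,v$ be centred in $D^-$, and $u',v'$ in $D$. Norms of functions are taken in $\ell_2(D)$. We claim that
\begin{equation}\label{eq:cross}
|a_{uv}\cdot\nabla Y_{u'v'}|+|a_{uv}\cdot\nabla\bar Y_{u'v'}|\lesssim\sa_{uv}\,\ta_{u'v'}~,\qquad\|\sa\|_{D^-}\lesssim\lambda^{\kappa/2}~,
\end{equation}
where
\[
\sa_{uv}=\lambda\|Mu\cdot Xv\|+\lambda^{d/2}\theta^{-1/2}+\mu\lambda/\theta+\lambda^\kappa\mu~,\qquad\theta=\theta(u,v)~.
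\]
By (\ref{eq:dY}), we have to bound $\lambda^2\sum_DMu\cdot Gv\cdot Gu'\cdot Gv'$. Conjugating the last two factors changes nothing below, since $h_v$ is even. Substitute $G=M+X$.

By (\ref{eq:tube}) and (\ref{eq:mass}), $\lambda\|Mu'\cdot Xv'\|\lesssim\mu$. The same bound holds for $\lambda\|Xu'\cdot Mv'\|$. For a packet $v'$ the proof is identical. For $v'=\delta_y$ we use (\ref{eq:Mpoint}), together with $|Xu'(z)|=|Y_{u'\delta_z}|\leq CA$ for $|z-y|\leq W$ and (\ref{eq:mass}) for $|z-y|>W$. With (\ref{eq:born}), this shows that
\[
\lambda\|Gu'\cdot Gv'-Xu'\cdot Xv'\|\lesssim\ta_{u'v'}~,\qquad\lambda\|Mu\cdot Gv\|\lesssim\sa_{uv}~.
\]
By the Cauchy--Schwarz inequality, only two terms remain. The first is $\lambda^2\sum Mu\cdot Mv\cdot Xu'\cdot Xv'$. For a packet $v$, it is
\[
\lesssim\lambda^2W^{-(d-1)}\cdot\theta^{-1}W^d\mu^2\lesssim\mu^2\lambda/\theta~.
\]
For a point mass $v$, it is $\lesssim\lambda^2W^{-1}W^{1/2}\cdot A\cdot W^{3/2}\mu\lesssim\lambda A\mu$ by (\ref{eq:tubepoint}). In the second term we use momentum conservation, as in (\ref{eq:r}):
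\[
\lambda^2|(Mu,\,Xv\cdot Xu'\cdot Xv')|\lesssim W^{d-2}A^3\lesssim\lambda^\kappa\mu^2~.
\]
Since $\ta_{u'v'}\geq\mu$, the first inequality of (\ref{eq:cross}) follows.

For the second inequality, note that $\sa_{uv}\lesssim\mu+\lambda^{d/2}\theta^{-1/2}\leq\lambda^\kappa A_{uv}$. It remains to bound $\int n^2\sa^2dk$. By (\ref{eq:theta}), the last three terms of $\sa$ contribute $\lesssim\lambda^{2\kappa}\mu^2$. For the first term, (\ref{eq:frame}) and (\ref{eq:Mpoint}) give
\begin{equation}\label{eq:T}
\lambda^2\int\|Mw_{x,k}\cdot Xv\|^2dk\lesssim\lambda^2\sum_{z\in D}\frac{|Xv(z)|^2}{(W+|z-x|)^{d-1}}~.
\end{equation}
The region $|z-x|\leq\lambda^{-2+\kappa}$ contributes $\lesssim\lambda^\kappa\mu^2$, by (\ref{eq:mass}). For the rest we use (\ref{eq:ward}). We have $|\langle v,Xv\rangle|\lesssim1$, by (\ref{eq:norm}) for a packet and by (\ref{eq:frms}) for a point mass. Therefore
\[
\|Gv\|^2\leq\eta^{-1}\big(\Im\omega\,\|Mv\|^2+|\langle v,Xv\rangle|\big)\lesssim\lambda^{-2}+\eta^{-1}\lesssim\eta_*^{-1}~.
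\]
The rest of (\ref{eq:T}) is thus $\lesssim\lambda^{2d-2\kappa}/\eta_*=\lambda^\kappa\mu^2$. This proves (\ref{eq:cross}).

\vspace{2mm}\noindent
{\bf Step 3: moments.} Let $\tilde a=(1+\mathcal L)a$ and $\sigma=\lambda^{\kappa/5}$. By (\ref{eq:Z})--(\ref{eq:cross}), for $\eps\ll\kappa$ we have $Y=\partial^*\tilde a+\tilde r$ on $D^{--}$, where on the event $\|Y\|_D\leq2$
\[
|\tilde a_{uv}\cdot\nabla Y_{u'v'}|+|\tilde a_{uv}\cdot\nabla\bar Y_{u'v'}|\leq\tilde\sa_{uv}\ta_{u'v'}~,\quad\|\tilde\sa\|_{D^{--}}\|\ta\|_D\leq\sigma^2~,\quad\|\tilde r\|_{D^{--}}\leq\sigma~.
\]
The norm (\ref{eq:norm}) is a maximum of Hilbertian seminorms. Let $|\cdot|_\alpha$ be one of those which define $\|\cdot\|_{D^{--}}$, with scalar product $\langle\cdot,\cdot\rangle_\alpha$. Introduce the Lipschitz cut-off $\vartheta=\min(1,(2-\|Y\|_D)_+)$. Almost everywhere on $\{\vartheta>0\}$, the derivatives of $|Y|_\alpha$ and of $\vartheta$ along $\tilde a_{uv}$ are at most $\tilde\sa_{uv}\|\ta\|_D$ in absolute value. Let $\Xi=\vartheta|Y|_\alpha$, and let $p\geq2$ be an integer. Integrating by parts,
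\[
\EE\,\Xi^{2p}=\EE\big[\langle Y,\partial^*\tilde a+\tilde r\rangle_\alpha\,|Y|_\alpha^{2p-2}\vartheta^{2p}\big]\leq Cp\,\sigma\,\EE\,\Xi^{2p-1}+Cp\,\sigma^2\,\EE\,\Xi^{2p-2}~.
\]
Here the first term accounts for $\tilde r$ and for the derivative of $\vartheta$, and the second for the derivatives of $\bar Y$ and $|Y|_\alpha$. By H\"older's inequality, $\EE\,\Xi^{2p}\leq(Cp\sigma)^{2p}$. Hence the event $\{\|Y\|_D\leq1,\ |Y|_\alpha\geq\lambda^{\kappa/6}\}$ has negligible probability.

All the seminorms of $Y$ are Lipschitz in $\eta$ and in the momenta, with constants bounded by a power of $1/\lambda$. A union bound over a net of polynomial size completes the proof.
\end{proof}

\subsection{Crossing the threshold in dimension three}

\begin{proof}[Proof of Lemma~\ref{l:high}]
For $\eta\geq\eta_*$, the first claim follows from (\ref{eq:frms}). Let $\eta\leq\eta_*$, $G=G(i\eta)$ and $G_*=G(i\eta_*)$. In this proof $M$ and $X$ are evaluated at $i\eta_*$. Let $0\leq\chi'\leq1$ be smooth on the scale $L$, equal to one on $\Lambda_{0.4}$ and supported in $\Lambda_{0.45}$, and put $B=\chi'(\Im G_*)\chi'$. The resolvent identity reads
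\[
G-G_*=G_*\big[-i(\eta_*-\eta)-(\eta_*-\eta)^2G\big]G_*~.
\]
Together with (\ref{eq:ward}), it implies that
\begin{equation}\label{eq:factor}
\chi'(G-G_*)\chi'=B^{1/2}\,\Gamma\,B^{1/2}~,\qquad\|\Gamma\|\leq2\eta_*/\eta\lessapprox1~.
\end{equation}
The same holds without the cut-off $\chi'$, which proves the first claim.

By (\ref{eq:frms}), $\|\chi p_{\eta_*}\|^2\lesssim\lambda L^3$. It thus suffices to treat $\tilde p=\chi\diag(G-G_*)$. Set
\[
q_1=\lambda^{2-\gamma}~,\quad t_1=\lambda^{2-\gamma/4}~,\qquad q_2=\lambda^{1-\gamma/8}~,\quad t_2=\lambda^{1-\gamma/32}~.
\]
Let $\Pi$ be a smooth, real, even Fourier multiplier, equal to $0$ for $|q|\leq2q_1$ and to $1$ for $|q|\geq3q_1$. As $|1-\widehat j(q)|\leq Cr|q|$,
\[
\|\tilde p-j*\tilde p\|\leq C\lambda^\gamma\|\tilde p\|+2\|\Pi\tilde p\|~.
\]
Split $\Pi^2=\Pi_1+\Pi_2$ smoothly into parts supported in $|q|\leq3q_2$ and in $|q|\geq2q_2$, and let $\phi_l=\chi\,\Pi_l\bar{\tilde p}$. These multipliers have kernels bounded in $\ell_1$, so $\|\phi_l\|_\infty\lessapprox1$. By (\ref{eq:factor}),
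\[
\|\Pi\tilde p\|^2=\sum_{l=1,2}\tr\phi_l(G-G_*)\lessapprox\sum_{l=1,2}\|B^{1/2}\phi_lB^{1/2}\|_1~.
\]
We show that both trace norms are $\lessapprox\lambda^{\gamma/32}L^3$.

\vspace{2mm}\noindent
{\bf Localisation near the Fermi surface.} Let $P_l=\beta((H_0-E)/t_l)$, where $0\leq\beta\leq1$ is smooth, compactly supported, and equal to one near zero. We have $\tr B\leq CL^3$, and we claim that
\begin{equation}\label{eq:shell}
\tr(1-P_l)^2B\lesssim\lambda^{\gamma/4}L^3~.
\end{equation}
The contribution of $\Im M$ is $\lesssim L^3\lambda^2/t_l$, by the Fourier transform. For that of $\Im X$, write $(1-P_l)^2$ as an integral of $e^{i\tau H_0}$ over $|\tau|\leq W^2$ against a measure of bounded variation. As in the proof of Lemma~\ref{l:tubes}, $\chi'e^{i\tau H_0}\chi'w_{x,k}$ is a superposition of vectors $w_{x',k'}$ with $|k'-k|\lesssim1/W$, of total weight $\lesssim1$. Computing the trace by (\ref{eq:frame}), we obtain the bound $L^3\max A_{uv}\int n^2dk\lesssim\lambda^{1-2\kappa}L^3$. This proves (\ref{eq:shell}). Consequently,
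\[
\|B^{1/2}(\phi_l-P_l\phi_lP_l)B^{1/2}\|_1\leq2\|\phi_l\|_\infty\|B^{1/2}(1-P_l)\|_2\|B^{1/2}\|_2\lessapprox\lambda^{\gamma/8}L^3~.
\]
We shall also use the following consequence of (\ref{eq:two}): if $\widehat\phi$ is negligible for $|q|\leq q_l$, then
\begin{equation}\label{eq:PphiP}
\|P_l\phi P_l\|_2^2\lesssim t_l^2q_l^{-1}\|\phi\|^2~.
\end{equation}

\vspace{2mm}\noindent
{\bf The term $\phi_2$} is decomposed in position. Write $\phi_2=\sum_\square\phi_\square$, using a partition of unity which is smooth on the scale $W$. As $Wq_2$ and $Wt_2$ grow like powers of $1/\lambda$, (\ref{eq:PphiP}) applies to $\phi_\square$, and the kernel of $P_2\phi_\square P_2$ is negligible outside a cube $\square'$ of side $CW$. By (\ref{eq:Mpoint}) and (\ref{eq:mass}),
\[
\|\ind_{\square'}B\ind_{\square'}\|_2^2\lesssim W^3(W+W^3\mu^2)\lesssim W^4~.
\]
H\"older's inequality with exponents $4,2,4$ gives
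\[
\|B^{1/2}P_2\phi_\square P_2B^{1/2}\|_1\lessapprox W^2\cdot t_2q_2^{-1/2}W^{3/2}\lessapprox\lambda^{\gamma/32}W^3~,
\]
and we sum over $O(L^3/W^3)$ cells.

\vspace{2mm}\noindent
{\bf The term $\phi_1$} is decomposed in momentum. Cut the torus into cubes $\nu$ of side $\asymp q_2$, and let $Q_\nu$ be the corresponding Fourier projections. Only $O(q_2^{-2})$ cubes meet the support of the symbol of $P_1$, and $\phi_1$ couples each cube to boundedly many others. By the H\"older and Cauchy--Schwarz inequalities,
\[
\|B^{1/2}P_1\phi_1P_1B^{1/2}\|_1^2\leq C\|P_1\phi_1P_1\|_2^2\sum_\nu\|Q_\nu BQ_\nu\|_2^2~.
\]
The first factor is $\lessapprox\lambda^{2+\gamma/2}L^3$ by (\ref{eq:PphiP}). To the sum, $\Im M$ contributes at most $C\|\chi'M\|_2^2\leq C\lambda^{-2}L^3$. Expand $X$ on both sides by (\ref{eq:frame}). Only momenta within $O(q_2)$ of $\nu$ contribute to the term $\nu$, and the integral of $n^2$ over them is $\lesssim q_2^2$. Since $|Y_{uv}|\lessapprox\lambda$, the contribution of $\Im X$ is
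\[
\lessapprox q_2^{-2}\cdot L^6\lambda^2q_2^4\lessapprox\lambda^{-2-\gamma/4}L^3~.
\]
Hence the trace norm is $\lessapprox\lambda^{\gamma/8}L^3$.
\end{proof}

It remains to control the slowly varying part of $p_\eta$. It is not yet known to be small, so we include it in the comparison operator.

\begin{proof}[Proof of Lemma~\ref{l:step}]
Write $G=G(i\eta)$, $p=p_\eta$ and $\eta^+=\lambda^{-\kappa/2}\eta$. Let $\iota=\frac12\lambda^{\kappa/2}\Im m_0$, and $[w]=\Re w+i\max(\Im w,\iota)$. Define, on $\ZZ^3$,
\[
F=m_0+j*\big(\chi\,([\diag G]-m_0)\big)~,\qquad N=(H_0-E-i\eta-\lambda^2F)^{-1}~.
\]
Each $F(z)$ is a convex combination of $m_0$ and of the numbers $[G_{yy}]$. Thus $\Im F\geq\iota$ always, and $|F|\lessapprox1$ on $\Omega$. In particular $\|N\|\lessapprox\lambda^{-2}$. By (\ref{eq:CT}), $N_{xy}$ is negligible for $|x-y|\geq L/1000$. All the expressions estimated below are bounded by a power of $1/\lambda$, so it suffices to estimate them on $\Omega$.

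\vspace{2mm}\noindent
{\bf Three bounds.} First,
\begin{equation}\label{eq:Nxx}
N_{xx}=m_0+O(\lambda)~.
\end{equation}
To see this, let $R_1=R(E+i\eta+i\lambda)$ and $U=\lambda^2F-i\lambda$. Then $N=\sum_{l\geq0}(R_1U)^lR_1$, where $\|R_1U\|\leq\|U\|_\infty/\lambda\leq1-\lambda\iota/2$. Since $r\lambda\iota$ grows like a power of $1/\lambda$, the terms with $l>cr$ have a negligible sum. The Fourier transform of $U$ is a measure supported in $|q|\leq1/r$. Its total variation is at most $\lambda+\lambda^2|m_0|+\lambda^2\|j\|\|\chi([\diag G]-m_0)\|\leq2\lambda$. By Lemma~\ref{l:contour}, the diagonal entries of the $l$-th term are at most $C^{l+1}(2\lambda)^l$ for $l\leq cr$. The term $l=0$ gives $m_0+O(\lambda)$, and (\ref{eq:Nxx}) follows. As a consequence, for $z\in\Lambda_{0.45}$,
\begin{equation}\label{eq:columns}
\|N\delta_z\|^2\leq\frac{\Im N_{zz}}{\lambda^2\iota}\lessapprox\lambda^{-2}~,\qquad\text{while}\quad\|G\delta_z\|^2\leq\frac{\Im G_{zz}}\eta\lessapprox\lambda^{-4}~.
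\end{equation}

Second, the entrywise product of $N$ and $G$ satisfies
\begin{equation}\label{eq:schur}
\big\|(N_{xz}G_{zx})_{x,z\in\Lambda_{0.45}}\big\|\lessapprox\lambda^{-2}~.
\end{equation}
Indeed, let $G_l=G(i2^l\eta)$, and stop at the first $l_0$ for which $2^{l_0}\eta\geq1$. Then $G=G_{l_0}-i\sum_{l<l_0}2^l\eta\,G_lG_{l+1}$. By (\ref{eq:ward}) and Lemma~\ref{l:high}, $2^l\eta\|G_l\delta_z\|^2\lessapprox1$. Thus $G_{zx}$ is the scalar product of a vector depending on $z$ with a vector depending on $x$, both of norm $\lessapprox1$. Schur's inequality for entrywise products gives (\ref{eq:schur}).

Third, let $D=\Lambda_{a-1/200}$, $D'=\Lambda_{a-1/400}$, and $o(z)=G_{zz}-F(z)$ for $z\in D'$. Then
\begin{equation}\label{eq:o}
\|o\|^2\lessapprox\lambda^{\gamma/32}L^3+\|p_{\eta^+}\|^2_{\ell_2(\Lambda_a)}~.
\end{equation}
Indeed, $G_{zz}$ is a Herglotz function, so $\Im G_{zz}(i\eta)/\eta$ is non-increasing in $\eta$. If $[G_{zz}]\neq G_{zz}$, it follows that $\Im G_{zz}(i\eta^+)<\frac12\Im m_0$. Hence $|[G_{zz}]-G_{zz}|\leq|p_{\eta^+}(z)|$ for all $z$, and (\ref{eq:o}) follows from Lemma~\ref{l:high}.

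\vspace{2mm}\noindent
{\bf Integration by parts.} Let
\[
\mathcal Q=\|j*(\chi p)\|^2_{\ell_2(D)}~,\qquad\phi=j*\big(\ind_D\,\overline{j*(\chi p)}\big)~.
\]
Then $\|\phi\|^2\leq\mathcal Q$ and $|\phi|\lessapprox1$. The function $\phi$ is negligible farther than $L/1000$ from $D$, so we restrict $x$ to this neighbourhood of $D$, and $\mathcal Q=\sum_x\phi(x)p(x)$. As in (\ref{eq:resolvent}),
\[
G_{xx}=N_{xx}-\sum_{z\in D'}N_{xz}\,(\lambda V_z+\lambda^2F(z))\,G_{zx}~.
\]
Multiply by $\phi(x)$, sum over $x$, and integrate by parts in $V_z$. The derivative of $G_{zx}$ combines with $F(z)$ into $o(z)$, and we obtain
\begin{multline}\label{eq:Q}
\EE\,\mathcal Q=\EE\sum_x\phi(x)(N_{xx}-m_0)+\lambda^2\,\EE\sum_{x,z}\phi(x)N_{xz}G_{zx}\,o(z)\\
-\lambda\,\EE\sum_{x,z}(\partial_z\phi(x))\,N_{xz}G_{zx}-\lambda^3\,\EE\sum_{y,z}(G\phi N)_{zy}\,(\partial_zF(y))\,N_{yz}~.
\end{multline}
The first term is $\lessapprox\lambda L^3$ by (\ref{eq:Nxx}). The second is $\lessapprox\EE[\mathcal Q^{1/2}\|o\|]$ by (\ref{eq:schur}). For the last two, recall that $|\partial_zG_{yy}|=\lambda|G_{yz}|^2$ and that $w\mapsto[w]$ is Lipschitz. By (\ref{eq:columns}),
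\[
\|\partial_z\phi\|_\infty+\|\partial_zF\|_\infty\leq C\lambda r^{-3}\|G\delta_z\|^2\lessapprox\lambda^{3-6\gamma}~.
\]
Apply the Cauchy--Schwarz inequality and (\ref{eq:columns}) for each $z$. The third term is $\lessapprox\lambda\cdot\lambda^{3-6\gamma}\cdot\lambda^{-1}\lambda^{-2}L^3$. The rows of $G\phi N$ have norm $\lessapprox\lambda^{-4}$, so the fourth term is $\lessapprox\lambda^3\cdot\lambda^{3-6\gamma}\cdot\lambda^{-4}\lambda^{-1}L^3$. Both bounds equal $\lambda^{1-6\gamma}L^3$. Therefore (\ref{eq:Q}) implies that
\[
\EE\,\mathcal Q\lessapprox\lambda^{1-6\gamma}L^3+\EE\|o\|^2~.
\]
Finally, $\|p\|^2_{\ell_2(D)}\leq2\mathcal Q+2\|\chi p-j*(\chi p)\|^2$. Lemma~\ref{l:high} and (\ref{eq:o}) complete the proof.
\end{proof}

\section{Application to the density of states}\label{s:applic}

We return to the Anderson model. Since the Main Proposition is uniform in the boundary condition, the infinite lattice and large finite systems can be treated together. Let $H$ be the operator (\ref{eq:H}) on $\ZZ^d$, or on a torus $(\ZZ/\ell\ZZ)^d$ with $\ell\geq3\lambda^{-2-\kappa}$. In either case, let $\rho_\lambda$ be its averaged density of states.

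\begin{thm}\label{thm}
Let $d\in\{2,3\}$, and let $I\subset\{2d-4<|E|<2d\}$ be a compact interval. For every sufficiently small $\kappa>0$ there are $C,\lambda_0>0$, independent of $\ell$, such that the following holds for $\lambda<\lambda_0$.
\begin{enumerate}
\item For all $E\in I$ and $0<\eta\leq\lambda^2$,
\[
\big|\EE\,(H-E-i\eta)^{-1}(0,0)-m_0(E)\big|\leq C\lambda^{2\kappa}~.
\]
\item For almost every $E\in I$, we have $|\rho_\lambda(E)-\rho_0(E)|\leq C\lambda^{2\kappa}$, where $\rho_0$ refers to $\ZZ^d$. In particular, the integrated density of states is Lipschitz on $I$ uniformly in $\lambda$. On the torus, for every interval $I'\subset I$, however short,
\[
\EE\,\#\{\text{eigenvalues of $H$ in $I'$}\}=\big(1+O(\lambda^{2\kappa})\big)\,\ell^d\int_{I'}\rho_0(E)\,dE~.
\]
\item On the torus, for all $E\in I$ and $\tau\geq0$,
\[
\big|\EE\exp\{i\tau(H-E)^{-1}(0,0)\}-\exp\{i\tau m_0(E)\}\big|\leq C\lambda^{2\kappa}~.
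\]
Thus, as $\lambda\to0$, the law of $(H-E)^{-1}(0,0)$ converges to the Cauchy law with centre $\Re m_0(E)$ and scale $\pi\rho_0(E)$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $E$ and $\eta$, and condition on the potential outside $\Lambda$. By the Schur complement formula, the restriction of $(H-E-i\eta)^{-1}$ to $\Lambda$ is the matrix $G(i\eta)$ of (\ref{eq:G}), with
\[
\Sigma=\ind_\Lambda H_0\ind_{\Lambda^c}\,(H_{\Lambda^c}-E-i\eta)^{-1}\,\ind_{\Lambda^c}H_0\ind_\Lambda~.
\]
This matrix satisfies B1)--B2), and does not depend on the potential in $\Lambda$. Apply Corollary~\ref{cor}, and then average over the potential outside $\Lambda$. By translation invariance, all $x\in\Lambda_{0.1}$ contribute equally, so
\[
\big|\EE\,\Phi\big((H-E-i\eta)^{-1}(0,0)\big)-\Phi(m_0)\big|\leq C\lambda^{2\kappa}~,\qquad0<\eta\leq\lambda^2~.
\]
The choice $\Phi(w)=w$ gives the first item. The second follows by Stieltjes inversion, since $\rho_0$ is bounded below on $I$. For the third, take $\Phi(w)=e^{i\tau w}$ and let $\eta\to0$; on the torus, $E$ is almost surely not an eigenvalue.
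\end{proof}

\end{document}
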